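\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\trid}{\triangleright}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\s}{\mathbb S}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Hm}{\mathcal H^{\mathrm{mk}}}
\newcommand{\Mb}{\overline M_{0,b}}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Oc}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\en}{\mathsf e}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Br}{\mathrm{Br}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lema}{Lemma}[section]
\newtheorem{theorem}[lema]{Theorem}
\newtheorem{prop}[lema]{Proposition}
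\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[lema]{Definition}
\newtheorem{example}[lema]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lema]{Remark}

\begin{document}

\title[Subracks and Hurwitz spaces]{Subracks and the Kodaira dimension of Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite group $G$, we decide which Hurwitz spaces of $G$-covers of the line with many marked branch points are of general type, when each ramification class occurs with positive frequency. If $G$ is non-abelian simple, all but finitely many of these spaces are of general type, with no condition on frequencies. For unmarked branch points, we prove general type for all but finitely many generating classes of involutions, outside the groups of dihedral type.
\end{abstract}
\maketitle

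\section*{Introduction}

\subsection{}
Let $G$ be a finite group. A connected $G$-cover of $\Pp^1$ with $b$ branch points is described by a tuple $(x_1,\dots,x_b)$ of non-trivial elements that generate $G$ and have product $1$. Up to automorphisms of $\Pp^1$, these covers are parametrized by the Hurwitz space $\Hm_b(G)$ if the branch points are marked, and by $\Hc_b(G)=\Hm_b(G)/\s_b$ if they are not. We consider the following problem.

\begin{quote}\emph{Given $G$, determine the birational type of the components of these spaces when $b$ is large.}\end{quote}

The problem matters in inverse Galois theory. For large $b$ one can find components defined over $\Q$, and one would like to parametrize them in order to produce rational points; see \cite{FV,De}. A component of general type admits no such parametrization.

\subsection{}
Most of the earlier work concerns transpositions in $\s_d$. In this case the unmarked space is unirational for $d\le 5$ and for a number of other pairs $(d,b)$; see \cite{Ge} and the survey in \cite{ST}. The closest result to ours is due to Farkas and Mullane \cite{FM}. They prove that the canonical class of the compactified marked Hurwitz \emph{stack} is big for $d\ge3$ and genus at least $2$, and that the marked Hurwitz \emph{space} is of general type for $d=3$. Bigness of the canonical class was also proved for a marked space of $W(E_6)$-covers in \cite{ADFIO}. To pass from bigness to general type one has to control the singularities. We know of no earlier answer for arbitrary $G$.

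\subsection{}
The braid group action on tuples that defines Hurwitz spaces also defines the Nichols algebra of a conjugacy class. Andruskiewitsch and Fantino \cite{AF} prove that such an algebra has infinite dimension without computing it. They look only at small subracks of the class, chiefly dihedral ones, and double them, for instance by adjoining inverses.

Small subracks also appear in our study of Hurwitz spaces. When branch points collide, their monodromies generate a subrack, and we bound the canonical class by numbers attached to these subracks. Marking the branch points amounts to taking $b$ copies of the rack instead of two, and then it only matters whether two colliding elements commute. For unmarked involutions, the decisive computation takes place in the dihedral racks, and doubled tuples $(y_1,y_1^{-1},y_2,y_2^{-1},\dots)$ provide the degeneration that we need. No statement about Nichols algebras enters the proofs.

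\subsection{}
We say that a tuple \emph{splits} if $\{1,\dots,b\}=I_1\sqcup I_2$, with both parts non-empty, in such a way that every conjugate of $x_i$ commutes with every conjugate of $x_{i'}$ for $i\in I_1$, $i'\in I_2$.

\begin{thmA}
Let $G$ be a finite group and $\varepsilon>0$. There is $b_0$ with the following property. Let $\Hc$ be a component of $\Hm_b(G)$, with $b\ge b_0$.
\begin{itemize}
\item[(a)] Assume that each conjugacy class occurring in the tuples of $\Hc$ occurs at least $\varepsilon b$ times. Then $\Hc$ is uniruled if its tuples split, and of general type otherwise.
\item[(b)] If $G$ is non-abelian simple, then $\Hc$ is of general type.
\end{itemize}
\end{thmA}

\begin{thmB}
Let $G$ be a finite group generated by a conjugacy class $X$ of involutions, such that $G/Z(G)$ has no abelian subgroup of index at most $2$. Assume that an element of $X$ fails to commute with at least $34$ others; this excludes only finitely many pairs $(G,X)$. Then, for $b$ large, every component of $\Hc_b(G)$ with all $x_i\in X$ is of general type.
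\end{thmB}

The classification of finite simple groups is not used. In the unmarked case the problem remains open for elements of higher order, and for the dihedral groups themselves; see Remark \ref{rem:dihedral}.

\subsection{}
Several tools are borrowed. Bogomolov expressions were used to obtain effective divisors on simply branched Hurwitz spaces in \cite{DP,GK}, and the bundles attached to representations of $\s_d$ are studied in \cite{CVZ}. The concavity argument in Proposition \ref{prop:hodge} is that of the height jump divisor \cite{BHJ}. The normal form in Lemma \ref{le:variance} goes back to Conway and Parker, see \cite[Appendix]{FV}. Lemma \ref{le:age} is a form of the Reid--Tai criterion, as in \cite{HM}.

\section{Notations and conventions}

We work over $\mathbb C$ and assume throughout that $b>300$. The order of $g\in G$ is $|g|$. Elements of $\R[G]$ are viewed as measures on $G$, and $\|\cdot\|$ is the Euclidean norm.

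\subsection{Racks and braids}
We write $x\trid y=xyx^{-1}$. A \emph{subrack} of $G$ is a subset closed under $\trid$. For $X\subset G$, let $\Gamma(X)$ be the graph on $X$ in which two elements are adjacent if they do not commute.

An elementary braid $\sigma$ acts on two consecutive entries of a tuple by $(x,y)\mapsto(x\trid y,x)$. The full twist of several consecutive entries conjugates them by their product. If $x,y$ are involutions and $g=xy$ has order $m\ge1$, then
\begin{equation}\label{eq:dihedral}
\sigma^n(x,y)=(g^nx,g^ny).
\end{equation}
The $m$ elements $g^nx$ form the \emph{dihedral rack} $\D_m$.

The space $\Hm_b(G)$ is the finite \'etale cover of $M_{0,b}$ whose fibre is the set of tuples modulo simultaneous conjugation, with this action as monodromy.

\subsection{Degenerations}
Let $\Hc$ be either a component of $\Hm_b(G)$, or a component of $\Hc_b(G)$ with all $x_i$ in one class. Put $\Sigma=1$ in the first case and $\Sigma=\s_b$ in the second. Let $U\subset\Hc$ be a dense open set lying over the locus of $M_{0,b}/\Sigma$ where $\Sigma$ acts freely. Let $Z\supset U$ be a smooth projective compactification, with simple normal crossing boundary and with a morphism to $\Mb/\Sigma$. The letter $E$ always denotes a component of $Z-U$.

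An \emph{arc} is a map from a disc, with coordinate $t$, to $Z$ that sends the punctured disc to $U$. After adjoining a root of $t$, it gives a family of stable marked curves. A node $\nu$ of the special fibre has a local equation $vw=t^{\ell_\nu}$, and we call $\ell_\nu\in\Q_{>0}$ its \emph{length}. Lengths are integers if $\Sigma=1$.

The vanishing cycle of $\nu$ encloses a set $I_\nu$ of $j=j_\nu\le b/2$ branch points. The corresponding side of the special fibre is the \emph{tail} of $\nu$. Loops inside the vanishing cycle give a tuple $(x_i)_{i\in I_\nu}$, defined up to braids and conjugation, which we call the \emph{type} of $\nu$. Let $g_\nu$ be its product and $H_\nu$ the group that it generates. We set
\[
\mu_\nu=\sum_{i\in I_\nu}\frac1{|H_\nu|}\sum_{h\in H_\nu}h\trid x_i\in\R[H_\nu],
\qquad p_\nu=\frac{j(b-j)}{b-1}\ \ge\ \frac j2 .
\]
The measure $\mu_\nu$ has mass $j$ and is central in $\R[H_\nu]$. Its support is the subrack generated by the type.

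By the nodes of $E$, and their lengths $\ell_\nu(E)$, we mean those of an arc transversal to $E$ at a general point. Near a point of $Z$, on a Kummer cover, the smoothing parameters of the nodes are monomials times units. Hence an arc with contact order $a_E$ along each $E$ has
\begin{equation}\label{eq:additive}
\ell_\nu=\sum\nolimits_E a_E\,\ell_\nu(E).
\end{equation}
Here, for $a_E>0$, the vanishing cycles of $E$ are among those of the arc, with the same types, and $\ell_\nu(E)=0$ for the others.

A \emph{test curve} is a map from a smooth projective curve $B$ to $Z$ whose image meets $U$. After a finite base change, $B$ carries a family of stable marked curves with an admissible $G$-cover \cite{ACV}. We may also assume that the ramification points are sections, and that all lengths are divisible by any prescribed integer.

\subsection{The canonical class}
We use the same symbols for divisor classes on $\Mb$ and for the classes that they induce on $Z$. Recall that
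\begin{equation}\label{eq:psi}
\psi_i=\sum_{I\ni i}\frac{(b-|I|)(b-|I|-1)}{(b-1)(b-2)}\,\delta_I ,
\end{equation}
so that $\psi=\sum\psi_i$ equals $\sum_E\sum_\nu\ell_\nu(E)p_\nu E$ on $Z$. If $\delta$ is the total boundary, then $\kappa=K_{\Mb}+\delta=\psi-\delta$ is ample. Pulling back logarithmic forms of top degree, we get
\[
K_Z=\kappa+\sum\nolimits_E(A(E)-1)E,
\]
where $A(E)\ge0$ is the log discrepancy. If $\Sigma=1$ and $E$ has no node, then $A(E)\ge1$.

\begin{lema}\label{le:bdpp}\cite[Th. 2.2]{BDPP}
A real divisor class on $Z$ that has non-negative degree on every test curve is pseudo-effective. \qed
\end{lema}

\begin{lema}\label{le:criterion}
Let $D=\sum d(E)E$ be pseudo-effective and put
\[
N(E)=A(E)+\sum\nolimits_\nu\ell_\nu(E)(p_\nu-1)-d(E).
\]
If $N(E)\ge1$ for all $E$, with strict inequality whenever $E$ has a node, then $\Hc$ is of general type.
\end{lema}

\begin{proof}
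We have $K_Z=D+\sum(N(E)-1)E$. The last sum dominates a positive multiple of $\kappa$, which is big on $Z$.
\end{proof}

\section{A technique from the Hodge index theorem}

Let $\Omega$ be a union of conjugacy classes that contains all the $x_i$. Let $\bar\mu$ be the average over $i$ of the uniform probability measure on the class of $x_i$. In this section, $Q$ is a $G$-invariant positive semidefinite quadratic form on $\R[\Omega]$ with $Q(\bar\mu)=0$. We write its matrix as $q(x,y)=u_x\cdot u_y$, for vectors $u_x$ in a Euclidean space. Thus $\sum\bar\mu(x)u_x=0$.

\begin{definition}
Given an arc, consider the dual graph of the limiting admissible cover. An edge above $\nu$ is given the length $\ell_\nu/|g_\nu|$. Each ramification point $y$ has a distinguished inertia generator $x(y)\in\Omega$. The \emph{charge} of a vertex is the sum of $|x(y)|\,u_{x(y)}$ over the ramification points on it; the total charge is $0$. A \emph{flow} is an antisymmetric vector-valued function $F$ on the oriented edges whose divergence is the charge. The \emph{energy} of the arc is
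\[
\en=\frac1{|G|}\min_F\sum_{\text{edges }e}\operatorname{length}(e)\,\|F(e)\|^2 .
\]
\end{definition}

\begin{prop}\label{prop:hodge}
The class $\sum_iq(x_i,x_i)\psi_i-\sum_E\en(E)E$ is pseudo-effective.
\end{prop}

\begin{proof}
Let $B$ be a test curve and let $Y\to B$ be the minimal resolution of the admissible cover. Above the $i$-th marked point there are $|G|/|x_i|$ disjoint sections $y$, each with $y^2=-\deg\psi_i/|x_i|$. The vector-valued divisor $R=\sum_y|x(y)|u_{x(y)}\,y$ has degree $0$ on the fibres, and
\[
R^2=-|G|\sum\nolimits_iq(x_i,x_i)\deg\psi_i .
\]
By the Hodge index theorem, $(R+\Phi)^2\le0$ for every vertical vector-valued divisor $\Phi$. Choose $\Phi$ so that $R+\Phi$ is orthogonal to all fibre components. View $\Phi$ as a function on the dual graphs of the fibres. Its slope is then a flow, up to sign, and $R\cdot\Phi=-\Phi^2$ is the integral of the squared slope. Hence $\sum q(x_i,x_i)\deg\psi_i$ is at least the sum of the energies at the points of $B$.

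It remains to see that an arc with contact orders $a_E$ has $\en\ge\sum a_E\en(E)$. If $a_E>0$, the graph of $E$ is obtained from that of the arc by contracting edges, so a flow for the arc induces a flow for $E$. The inequality follows from \eqref{eq:additive}, and Lemma \ref{le:bdpp} applies.
\end{proof}

\begin{lema}\label{le:energy}
\emph{(i)} For every arc, $\en\ge\sum_\nu\ell_\nu Q(\mu_\nu)$.

\emph{(ii)} Let $c>0$. Assume that $Q(\mu)\ge c\,\dist(\mu,\R\bar\mu)^2$ for all $\mu$, and that $\bar\mu\ge c$ on a generating set of $G$. Let $C_0$ be a component of the special fibre with at least $b/2$ marked points and at most $1/c$ nodes, each of length at least $c$. If the monodromy group $G_0$ over $C_0$ is not $G$, then $\en\ge c'b^2$, where $c'>0$ depends only on $G$ and $c$.
\end{lema}

\begin{proof}
(i). The preimage of the tail of $\nu$ has $|G|/|H_\nu|$ connected components. Each has a total charge of squared norm $|H_\nu|^2Q(\mu_\nu)$, which leaves it through $|H_\nu|/|g_\nu|$ edges of length $\ell_\nu/|g_\nu|$. By Cauchy--Schwarz, these edges contribute at least $\ell_\nu|H_\nu|Q(\mu_\nu)$. Now sum over the components and over $\nu$.

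(ii). A vertex above $C_0$ has a charge of squared norm $|G_0|^2Q(\mu_0)$, where $\mu_0$ is a measure of mass at least $b/2$ supported in $G_0$. Thus $\mu_0$ vanishes at a point where $\bar\mu\ge c$. It follows that $\dist(\mu_0,\R\bar\mu)$ is at least a constant times $b$. The charge leaves through at most $|G|/c$ edges of length at least $c/|G|$, and Cauchy--Schwarz applies again.
\end{proof}

\subsection{Applications}
We need a form that is positive on the abelian subracks with two generators.

\begin{lema}\label{le:form}
Let $\Omega=G-Z(G)$. Let $X\subset\Omega$ be a union of classes that generates $G$, with $\Gamma(X)$ connected, and let $c>0$. There is $C\ge1$ such that, whenever $\bar\mu\ge c$ on $X$, one can choose $Q$ with
\begin{itemize}
\item $|q(x,y)|\le C$ for all $x,y$;
\item $q(x,y)\ge1$ if $xy=yx$;
\item $Q(\mu)\ge\dist(\mu,\R\bar\mu)^2$ for all $\mu$.
\end{itemize}
\end{lema}

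\begin{proof}
Every $y\in\Omega$ has a neighbour in $X$, because $X$ generates $G$. Put
\[
Q_1(\mu)=\sum_{x\in X,\ y\in\Omega,\ xy\ne yx}\Big(\mu(y)-\frac{\bar\mu(y)}{\bar\mu(x)}\mu(x)\Big)^2 .
\]
By connectedness, the kernel of $Q_1$ is $\R\bar\mu$. Its matrix vanishes at distinct commuting pairs and is at least $1$ on the diagonal.

Define a symmetric matrix $Q_2$ as follows. Its entry at a distinct commuting pair is $1$. For $y\notin X$, its entries at the pairs $(x,y)$, with $x\in X$ adjacent to $y$, have a common value, chosen so that the row $y$ annihilates $\bar\mu$. For $x\in X$, the entry at $(x,x)$ is then chosen so that the row $x$ annihilates $\bar\mu$. All other entries are $0$.

Both forms are $G$-invariant and depend continuously on $\bar\mu$, which ranges over a compact set. So $Q=Q_2+\lambda Q_1$ works for one large $\lambda$, independent of $\bar\mu$.
\end{proof}

\begin{theorem}\label{th:marked}
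Let $\varepsilon>0$ and let $\Hc$ be a component of $\Hm_b(G)$. Let $X$ be the union of the classes that occur at least $\varepsilon b$ times in its tuples. Assume that
\begin{itemize}
\item[(H1)] no $x_i$ is central;
\item[(H2)] $X$ generates $G$, and $\Gamma(X)$ is connected.
\end{itemize}
If $b$ is large enough in terms of $G$ and $\varepsilon$, then $\Hc$ is of general type.
\end{theorem}

\begin{proof}
Take $Q$ and $C$ from Lemma \ref{le:form}, with $c=\varepsilon/|G|$, and let $\eta=1/(20C)$. Put
\[
h_\nu=\sum_{i\in I_\nu}q(x_i,x_i)+C\,\frac{j(j-1)}{b-1},\qquad
d(E)=\eta\Big(\sum_\nu\ell_\nu(E)h_\nu-\en(E)\Big).
\]
By \eqref{eq:psi} and Proposition \ref{prop:hodge}, $\sum d(E)E$ is pseudo-effective. We check the condition of Lemma \ref{le:criterion}. It is clear if $E$ has no node. Otherwise, Lemma \ref{le:energy} (i) gives $N(E)\ge\sum\ell_\nu\gamma_\nu$, where
\[
\gamma_\nu=p_\nu-1-\eta h_\nu+\eta Q(\mu_\nu).
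\]
For large $b$ we have the following bounds.
\begin{itemize}
\item If $j\ge3$, then $\eta h_\nu\le j/10\le p_\nu/5$ and $p_\nu>5/2$, so $\gamma_\nu>1$.
\item If the type is a commuting pair $(x,y)$, then $\mu_\nu=x+y$, so $\gamma_\nu\ge1+2\eta-O(1/b)>1$.
\item If the type is a non-commuting pair, then $\gamma_\nu\ge p_\nu-1-\eta h_\nu>1/2$.
\end{itemize}
The lengths are integers. Hence $N(E)>1$, except possibly when $E$ has a single node, of length $1$, whose type is a non-commuting pair $(x_1,x_2)$.

In that case the monodromy around $E$ is the full twist of this pair, and it fixes the tuple up to conjugation. So some $w\in G$ centralizes $x_3,\dots,x_b$ and satisfies $w\trid x_1=(x_1x_2)\trid x_1\ne x_1$. Thus $\langle x_3,\dots,x_b\rangle\ne G$. Lemma \ref{le:energy} (ii) now gives $N(E)\ge\eta\,\en(E)>1$ for large $b$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $X$ be a union of classes that generates $G$. Each component of $\Gamma(X)$ is stable under conjugation by its own elements and commutes with the other components. It is therefore a union of classes.

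(a). If the tuple does not split, this observation gives (H1) and (H2), and Theorem \ref{th:marked} applies.

Assume that it splits, with $|I_1|\ge3$. Take a general configuration in $\mathbb A^1$ and translate the points of $I_2$ by $t\in\mathbb A^1$. This is a non-constant rational curve through a general point of $M_{0,b}$. At each of the finitely many excluded values of $t$, one point of $I_1$ meets one point of $I_2$. The monodromy there is the full twist of a commuting pair, which acts trivially. These loops generate the fundamental group of the curve, so it lifts to $\Hc$ through any point above it.

(b). Take $\varepsilon=1/|G|$ in Theorem \ref{th:marked}. Then $X$ is not empty, so it generates $G$. The components of $\Gamma(X)$ generate commuting normal subgroups, so there is only one.
\end{proof}

\begin{example}
For every $d\ge3$, the space of simply branched covers of degree $d$ with marked branch points is of general type in large genus. For $d=3$ this is contained in \cite{FM}.
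\end{example}

\section{A technique from doubled tuples}

From now on, $X$ is a conjugacy class of involutions that generates $G$, and $\Hc$ is a component of $\Hc_b(G)$ with all $x_i\in X$. In this section we construct a second pseudo-effective class. For a torsion-free sheaf on a surface, put $\Delta=c_1^2/\rk-2\ch_2$. We rely on two known results.

\begin{theorem}\label{th:tools}
Let $S$ be a smooth projective surface.

\emph{(i)} \cite[Th. 7.3.3]{HL} If $\Fc$ is torsion-free and $\Delta(\Fc)<0$, then there is $\Fc'\subset\Fc$ such that $\xi=c_1(\Fc')/\rk\Fc'-c_1(\Fc)/\rk\Fc$ has $\xi^2>0$ and is positive on ample classes.

\emph{(ii)} \cite{Oh} Let $\Ec$ be a vector bundle with a flat connection that has logarithmic poles along a simple normal crossing divisor $\sum D$. Then $c_1(\Ec)=-\sum\tr(\Res_D)D$ and
\[
2\ch_2(\Ec)=\sum_D\tr(\Res_D^2)D^2+2\sum_{\text{crossings of }D,\,D'}\tr(\Res_D\Res_{D'}).\qed
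\]
\end{theorem}

If $S$ is fibred over a curve, the class $\xi$ in (i) is positive on the fibres. Hence $\Delta(\Fc)\ge0$ whenever $\Fc$ is semistable on the general fibre.

\subsection{Splitting types}
Fix an irreducible unitary representation $\rho$ of $G$, of dimension $r$. Write $\langle\,\cdot\,\rangle=\frac1r\tr$ and $f=\langle(1-x)/2\rangle$, for $x\in X$. A $G$-cover $Y\to\Pp^1$ defines a vector bundle on $\Pp^1$, whose local sections are the equivariant maps from $Y$ to $\rho$. We denote by $\Var$ the variance of the $r$ degrees of its line bundle summands.

\begin{lema}\label{le:variance}
For a general cover in $\Hc$, $\Var\le b/8+C_G$, where $C_G$ depends only on $G$.
\end{lema}

\begin{proof}
If a tuple has more than $2|X|$ entries, some $y$ occurs three times. By braids we move two copies to the end; the remaining entries still generate $G$. Since $y^2=1$, the pair $(y,y)$ can be conjugated by any of the remaining entries without changing them. So $y$ can be replaced by any element of $X$. By iteration, the braid orbit contains all the tuples
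\[
(x'_1,\dots,x'_{b'},y_1,y_1,\dots,y_n,y_n),\qquad y_1,\dots,y_n\in X,
\]
for a fixed generating tuple $(x'_i)$ with $b'\le2|X|$.

Start from a cover with tuple $(x'_i)$, whose variance is bounded in terms of $G$. Over an unramified point $z=0$, glue the sheets in pairs according to $y\in X$. The result is locally $G\times_{\langle y\rangle}\{w^2=z^2\}$. The smoothing $w^2=z^2-t$ adds the pair $(y,y)$ to the tuple. The gluing replaces the bundle $\Ec$ by $\Ec'=\ker(\Ec\to\Ec|_0/\rho^y)$, where $\Ec|_0=\rho$. By semicontinuity, the variance can only decrease under smoothing. So it suffices to find, at each of the $n\le b/2$ steps, an element $y$ with $\Var\Ec'\le\Var\Ec+1/4$.

Let $\Fc_a\subset\Ec$ be the sum of the summands of degree at least $a$. Let $k_a$ be the number of summands of degree $a$, and $\bar a$ the mean degree. Let $M_a$ be the rank of the projection $(1-y)/2$ on $\Fc_a|_0$, and put $m_a=M_a-M_{a+1}$. The induced filtration of $\Ec'$ has quotients $\Oc(a)^{k_a-m_a}\oplus\Oc(a-1)^{m_a}$, so it splits.

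Now $M_a$ is at least the trace of the product of $(1-y)/2$ with the orthogonal projection on $\Fc_a|_0$. By Schur's lemma, the average of $M_a$ over $y\in X$ is therefore at least $f\rk\Fc_a$. Also $\sum m_a=fr$. Summing by parts, we find $y$ with $\sum am_a\ge fr\bar a$. For this $y$, the mean square of the degrees increases by at most $f-2f\bar a$, and the mean becomes $\bar a-f$. The variance increases by at most $f-f^2\le1/4$.
\end{proof}

We choose $U$ so small that Lemma \ref{le:variance} holds on $U$ for all $\rho$.

\subsection{Chern classes}
We call a node \emph{small} if $j_\nu\le100$, and \emph{large} otherwise. The element
\[
z_\nu=(j_\nu-\mu_\nu)/4
\]
is central in $\R[H_\nu]$ and has rational eigenvalues. Its eigenspaces record how $\rho$ decomposes over the subrack. If $z_\nu$ and $g_\nu$ act on a common eigenspace by $\zeta$ and $e^{2\pi i\alpha}$, let $\omega_\nu$ act on it by $\dist(\zeta-\alpha,\Z)^2$.

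Let $B$ be a test curve with sufficiently divisible lengths. Let $\pi:S\to B$ be the minimal resolution of the stable family, with sections $\sigma_i$. A node of length $\ell$ gives a chain of $\ell$ nodes in a fibre of $S$. If $e$ is one of those coming from a small node, let $T_e$ be the sum of the fibre components on its tail side, and let $z_e=z_\nu$.

The $T_e$ are nested or disjoint, and they can be contracted to smooth points. This gives $\varpi:S\to S_1$, with $T_e^2=-1$ and $K_S=\varpi^*K_{S_1}+\sum T_e$. Let $\Ec_1$ be the vector bundle on $S_1$ of equivariant maps from the normalized cover to $\rho$. In the next two lemmas, $\psi$ stands for its degree on $B$, and the sums run over the nodes of the stable family.

\begin{lema}\label{le:upper}
We have
\[
\frac{\Delta(\Ec_1)}r\le\frac{f(1-f)}4\,\psi-\sum_{\nu\text{ small}}\ell_\nu\big(\langle z_\nu^2\rangle-\langle z_\nu\rangle^2+\langle\omega_\nu\rangle\big)+\sum_{\nu\text{ large}}\frac{\ell_\nu}4 .
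\]
\end{lema}

\begin{proof}
Near $T_e$ the monodromy of the cover lies in $H_\nu$. So $z_e$ is a flat endomorphism there of the local system defined by $\rho$. For nested tails these endomorphisms commute. For a fibre component $C$, put $w_C=\sum_{T_e\supset C}(z_e-\frac12)$.

Let $\Ec$ be the logarithmic extension of the flat bundle to $S$ determined by two conditions: the residue along $\sigma_i$ is $(1-x_i)/4$, and $\Res_C-w_C$ has eigenvalues in $[0,1)$. It agrees with $\Ec_1$ away from the $T_e$. If $C$ is a component of the stable family, the monodromy around $C$ is trivial and $w_C$ has integer eigenvalues. Hence $\Res_C=w_C$ for such $C$.

Let $d_e$ be the increment of the residue across a node $e$ of a fibre of $S$, towards the tail. Since the fibres are reduced, their terms in Theorem \ref{th:tools} (ii) add up to $-\sum_e\tr d_e^2$. Since $z_e$ is central, the crossings with the sections give $2\sum\tr z_e(z_e-\frac12)$, summed over the $e$ that come from small nodes.

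Consider the chain of a small node, and a common eigenspace with eigenvalues $\zeta$ and $e^{2\pi i\alpha}$. With the appropriate orientation of $g_\nu$, the numbers $d_e$ are congruent to $\alpha$ modulo $\Z$. They differ from $\zeta-\frac12$ by less than $1$, and their mean is $\zeta-\frac12$. So they take at most two consecutive values, and their mean square is
\[
(\zeta-\tfrac12)^2+\tfrac14-\dist(\zeta-\alpha,\Z)^2 .
\]
On the chain of a large node, the same argument gives mean $0$ and mean square at most $\frac14$. Therefore
\begin{equation}\label{eq:ch2}
\frac{2\ch_2(\Ec)}r\ge-\frac f4\psi+\sum_{\text{small}}\ell_\nu\big(\langle z_\nu^2\rangle-\tfrac12+\langle\omega_\nu\rangle\big)-\sum_{\text{large}}\frac{\ell_\nu}4 .
\end{equation}

Write $c_1(\Ec)=\varpi^*c_1(\Ec_1)+\sum n_eT_e$. Then $n_e=-c_1(\Ec)\cdot T_e=\tr z_e-\tr d_e$, which has mean $r/2$ along each chain. We have $\chi(\Ec)\le\chi(\Ec_1)$, because $\varpi_*\Ec\subset\Ec_1$ has finite colength and $R^1\varpi_*\Ec$ has finite length. By Riemann--Roch, this says that
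\[
2\ch_2(\Ec_1)\ge2\ch_2(\Ec)+\sum n_e .
\]
So \eqref{eq:ch2} holds for $\Ec_1$ without the term $-\frac12$.

Finally, let $\Br=\varpi_*\sum\sigma_i$. The class $c_1(\Ec_1)$ is $-\frac{rf}2\Br$ plus a vertical divisor disjoint from $\Br$. Hence
\[
\frac{c_1(\Ec_1)^2}{r^2}\le\frac{f^2}4\Big(-\psi+\sum_{\text{small}}\ell_\nu j_\nu^2\Big).
\]
Since $\langle z_\nu\rangle=fj_\nu/2$, the lemma follows.
\end{proof}

\begin{lema}\label{le:lower}
If $\Var$ is the variance on the general fibre, then
\[
\frac{\Delta(\Ec_1)}r\ge-\frac{\sqrt{\Var}}{b-2}\sum_{\nu\text{ small}}\ell_\nu\,j_\nu(j_\nu-1).
\]
\end{lema}

\begin{proof}
The class $\Lambda=\varpi_*(K_{S/B}+\sum\sigma_i)$ is the direct image of a nef class, so it is nef. It has degree $b-2$ on the fibres and degree $0$ on the inner components of the remaining chains. Moreover $\Lambda\cdot\Br=\sum_{\text{small}}\ell_\nu j_\nu(j_\nu-1)$.

Let $\Fc_a\subset\Ec_1$ be the saturated subsheaf that is generically the sum of the summands of degree at least $a$. Put $v_a=\rk\Fc_a/r$, and keep the notation $k_a$, $\bar a$. For $k_a\ne0$, let
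\[
\xi_a=c_1(\Fc_a/\Fc_{a+1})/k_a-c_1(\Ec_1)/r .
\]
The quotients $\Fc_a/\Fc_{a+1}$ have $\Delta\ge0$, so $\Delta(\Ec_1)\ge-\sum k_a\xi_a^2$. The class $\xi_a-\frac{a-\bar a}{b-2}\Lambda$ has degree $0$ on the fibres, hence non-positive square. Thus $\xi_a^2\le\frac{2(a-\bar a)}{b-2}\,\xi_a\cdot\Lambda$. Summing by parts,
\[
\Delta(\Ec_1)\ge-\frac2{b-2}\sum_{a\in\Z}\big(c_1(\Fc_a)-v_ac_1(\Ec_1)\big)\cdot\Lambda .
\]

The pull-back of $\Ec_1$ to the cover is contained in the trivial bundle. It contains the trivial bundle twisted by minus the pull-back of $\frac12\Br$ and of the inner components of the chains. Consequently, subsheaves of $\Ec_1$ have $\Lambda$-slope at most $0$, and torsion-free quotients have $\Lambda$-slope at least $-\frac12\Lambda\cdot\Br$. So the $a$-th term of the last sum is at most $\frac r2\min(v_a,1-v_a)\,\Lambda\cdot\Br$. The sum $\sum_a\min(v_a,1-v_a)$ is the mean distance of the degrees to their median, which is at most $\sqrt{\Var}$.
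\end{proof}

For $\mu\in\R[X]$ of mass $j$, put $P(\mu)=\|\mu\|^2-j^2/|X|$. Let $\iota_\nu\ge0$ be $16$ times the normalized trace of $\omega_\nu$ in the regular representation of $H_\nu$. As this representation is real, $\iota_\nu$ does not depend on the orientation of $g_\nu$.

\begin{prop}\label{prop:bogomolov}
There is a constant $C$, depending only on $G$, such that the following class is pseudo-effective:
\[
\Big(1-\frac1{|X|}\Big)\psi-\sum_E\Big(\sum_{\nu\text{ small}}\ell_\nu(E)\big(P(\mu_\nu)+\iota_\nu-Cb^{-1/2}\big)-4\sum_{\nu\text{ large}}\ell_\nu(E)\Big)E .
\]
\end{prop}

\begin{proof}
Combine Lemmas \ref{le:variance}, \ref{le:upper} and \ref{le:lower}, multiply by $16r^2/|G|$ and sum over $\rho$. With the weights $r^2/|G|$, the average of $\langle\,\cdot\,\rangle$ is the normalized trace of the regular representation. By the orthogonality of characters, the average of $(1-2f)^2$ is $1/|X|$. So $4f(1-f)$ averages to $1-1/|X|$, and
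\[
16\big(\langle z_\nu^2\rangle-\langle z_\nu\rangle^2\big)=\langle\mu_\nu^2\rangle-j_\nu^2(1-2f)^2
\]
averages to $P(\mu_\nu)$. Now use \eqref{eq:additive} and Lemma \ref{le:bdpp}.
\end{proof}

\section{A technique from the dihedral racks}

Let $k$ be the valency of $\Gamma(X)$. Let $L(\mu)=\sum(\mu(x)-\mu(y))^2$, summed over the edges of $\Gamma(X)$, be the Laplacian form. Let $a$ be its least eigenvalue on the measures of mass $0$, so that $L\ge aP$.

\begin{lema}\label{le:gap}
If $k\ge34$, then $a>9$. Only finitely many pairs $(G,X)$ have $k<34$.
\end{lema}

\begin{proof}
Let $\rho$ be an irreducible constituent of the $a$-eigenspace, of dimension $r$. It is non-trivial, so $f\ge1/r$. For $u\in\rho$, Schur's lemma and the triangle inequality give
\[
4|X|f\|u\|^2=\sum_{x\in X}\|u-x\cdot u\|^2=\sum_{x}\sum_{y\text{ adjacent to }x}|u(y)-u(x\trid y)|^2\le8a\|u\|^2,
\]
because $y$ and $x\trid y$ are both adjacent to $x$. Thus $|X|\le2ar$. The trace of the square of the adjacency matrix gives $r(k-a)^2\le k|X|$. Hence $(k-a)^2\le2ak$, which is impossible if $a\le9$ and $k\ge34$.

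Assume that $k>0$, and let $x,y\in X$. The neighbours of $x$ generate a subgroup that is normalized by every element of $X$, so they generate $G$. One of them is therefore adjacent to $y$, and $|X|\le k^2+1$. This bounds $|G/Z(G)|$, and then $|[G,G]|$ by Schur's theorem. Finally, $[G,G]$ has index at most $2$.
\end{proof}

We make the following assumptions.
\begin{itemize}
\item[(H3)] $G/Z(G)$ has no abelian subgroup of index at most $2$.
\item[(H4)] $k\ge18$ and $a>9$.
\end{itemize}
Fix $\beta$ with $9<\beta<\min(a,10)$, and let $\theta>0$ be small. Put $Q=L-(\beta+\theta)P$. Define $s>0$ by $s\,(L-\theta P)(x)=\frac12+\theta$, for $x\in X$. Let $D$ be $s$ times the class of Proposition \ref{prop:hodge} plus $s\beta$ times the class of Proposition \ref{prop:bogomolov}. In the notation of Lemma \ref{le:criterion},
\begin{equation}\label{eq:N}
N(E)=A(E)+\sum_\nu\ell_\nu\gamma_\nu+s\Big(\en(E)-\sum_{\nu\text{ small}}\ell_\nu Q(\mu_\nu)\Big),
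\end{equation}
where
\[
\gamma_\nu=(\tfrac12-\theta)p_\nu-1+
\begin{cases}
s\big((L-\theta P)(\mu_\nu)+\beta\iota_\nu-\beta Cb^{-1/2}\big),&\nu\text{ small},\\
-4s\beta,&\nu\text{ large}.
\end{cases}
\]
The last term of \eqref{eq:N} is non-negative by Lemma \ref{le:energy} (i).

\begin{lema}\label{le:weights}
If $\theta$ is small enough, and then $b$ is large enough, the following hold.
\begin{itemize}
\item[(i)] If $\nu$ is large, $\gamma_\nu>12$.
\item[(ii)] If $j=2$ and $m=|g_\nu|$, then $\gamma_\nu>2/m$.
\item[(iii)] If $j=3$ or $4$, then $\gamma_\nu>j/2-1$.
\item[(iv)] If $\nu$ is small, $\gamma_\nu>j/2-1-1/(4|G|)$.
\item[(v)] If $\nu$ is small, $\gamma_\nu>j/2-1+\|\mu_\nu\|^2/2-j^2/36$.
\end{itemize}
In particular $\gamma_\nu>2/|G|$ for all $\nu$, and $\gamma_\nu>1$ if $j\ge4$.
\end{lema}

\begin{proof}
As $\theta\to0$, $s$ tends to $1/(2k)$. This gives (i), since $p_\nu>50$. There are finitely many small types, independently of $b$. For each of them, as $b\to\infty$ and $\theta\to0$, $\gamma_\nu$ tends to
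\[
\gamma^0_\nu=\frac j2-1+\frac{L(\mu_\nu)+\beta\iota_\nu}{2k}.
\]
Now (iv) is clear, and (v) follows from $L(\mu_\nu)\ge(k+1)\|\mu_\nu\|^2-j^2$.

(iii). Suppose that $L(\mu_\nu)=\iota_\nu=0$. The first equality gives $H_\nu=G$. By the second, $g_\nu$ is a scalar in every irreducible representation, so it is central. Then $G/Z(G)$ is a quotient of
\[
\langle y_1,\dots,y_4\mid y_i^2,\ y_1y_2y_3y_4\rangle\simeq\Z^2\rtimes\Z/2,
\]
contrary to (H3).

(ii). For $m=1$ and $m=2$, the limits of $\gamma_\nu$ as $b\to\infty$ are $2+2\theta$ and $1+2s\theta/|X|$. Let $m\ge3$. Then $\mu_\nu$ is uniform on $\D_m$, so $L(\mu_\nu)\ge\frac4m(k-m+1)$. On the two-dimensional representations of the dihedral group, $z_\nu=\frac12$. Hence
\[
\iota_\nu\ge\frac{16}m\sum_{i=1}^{m-1}\Big(\frac im-\frac12\Big)^2=\frac{4(m-1)(m-2)}{3m^2}.
\]
It follows that
\[
\gamma_\nu^0-\frac2m\ge\frac{2(m-1)}{mk}\Big(\frac{\beta(m-2)}{3m}-1\Big),
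\]
which is positive because $\beta>9$.
\end{proof}

The lengths need not be integers now. The loop around $E$ permutes the branch points by some $\tau\in\s_b$, which induces an automorphism of the special fibre. For a component $C$ of this fibre, let $\tau_C$ be the first power of $\tau$ that preserves $C$, and let $n$ be its order on $C$. If $n\ge2$, the special points of $C$ form $c_1$ free orbits and $c_0\le2$ fixed points. We call $(n,c_1,c_0)$ the \emph{shape} of $C$. The \emph{age} of $C$ is $\sum\lambda$, where $e^{2\pi i\lambda}$, $0\le\lambda<1$, runs over the eigenvalues of $\tau_C$ on the cotangent space to the moduli of $C$. Our convention is that $\tau$ multiplies $t^\lambda$ by $e^{2\pi i\lambda}$.

\begin{lema}\label{le:age}
The number $A(E)$ is at least the age of each component. Assume that $A(E)<1$. Then $E$ has a node, and:
\begin{itemize}
\item[(i)] every component with $n\ge2$ has $n\le4$ and at most $6$ special points;
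\item[(ii)] the shapes with $c_0\ge1$ are among $(2,1,1)$, $(2,1,2)$, $(2,2,1)$, $(3,1,1)$, $(4,1,1)$, with ages at least $0$, $\frac12$, $\frac12$, $\frac13$, $\frac34$ respectively;
\item[(iii)] the lengths in each $\tau$-orbit of nodes add up to at least $1/12$.
\end{itemize}
\end{lema}

\begin{proof}
Take as local coordinates on $\Mb$ the smoothing parameters of the nodes, together with $\tau$-eigenfunctions $u_i$ along the stratum. A generator of $K_{\Mb}+\delta$ is $\prod u_i$ times a wedge of logarithmic differentials. So $A(E)$ is at least the sum of the orders in $t$ of the $u_i$. If $C$ has an orbit of size $o$, each exponent $\lambda$ of $\tau_C$ gives the exponents $(\lambda+i)/o$ of $\tau$, for $0\le i<o$. Their sum is at least $\lambda$. This proves the first claim.

Let $\chi$ be the character of $\langle\tau_C\rangle$ on the tangent line at a fixed point of $C$. The tangent space to the moduli of $C$ is the sum of the tangent lines at the special points, minus $1+\chi+\chi^{-1}$. So the age is $c_1(n-1)/2$ if $c_0=2$. It is smaller by at most $(n-1)/n$ if $c_0=1$, and by $1$ if $c_0=0$. This gives (i) and (ii). If $E$ had no node, (i) would force $\tau=1$, and then $A(E)\ge1$.

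Let $\nu$ have an orbit of size $o$. If $\tau^o$ preserves its two branches, then $e^{2\pi io\ell_\nu}$ is the product of the two multipliers. They have order at most $4$, so $o\ell_\nu\in\frac1{12}\Z$. If $\tau^o$ exchanges the branches, then $\tau^{2o}$ has the same multiplier on both, so $2o\ell_\nu\ge\frac14$.
\end{proof}

\begin{theorem}\label{th:unmarked}
Assume \emph{(H3)} and \emph{(H4)}. If $b$ is large enough in terms of $G$, then $\Hc$ is of general type.
\end{theorem}

\begin{proof}
We apply Lemma \ref{le:criterion} to $D$. If $E$ has no node, then $N(E)=A(E)\ge1$. Let $E$ have a node, and suppose that $N(E)\le1$. By \eqref{eq:N},
\begin{equation}\label{eq:absurd}
A(E)+\sum\nolimits_\nu\ell_\nu\gamma_\nu\le1 .
\end{equation}
Thus Lemma \ref{le:age} applies. Each orbit of nodes contributes more than $1/(6|G|)$ to \eqref{eq:absurd}, and there is no large node. Let $C_0$ be the component that lies in no tail. It has at least $b/100>6$ special points, so $\tau$ acts trivially on it. It follows that $C_0$ has at most $6|G|$ nodes, each of length at least $1/12$.

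Contract all the tails. Since $\tau$ is trivial on $C_0$, the family descends to the product of $\Pp^1$ with the $t$-disc. The branch points sweep out a curve in this product. The monodromy around $E$ is the product of the local braids of this curve at the points where the tails were attached. It acts on the tuple as conjugation by some $w\in G$, and $w$ centralizes the monodromy group $G_0$ over $C_0$.

If $G_0\ne G$, then $\en(E)\ge c'b^2$ by Lemma \ref{le:energy} (ii). On the other hand $\sum\ell_\nu Q(\mu_\nu)$ is bounded in terms of $G$, by \eqref{eq:absurd}. So \eqref{eq:N} gives $N(E)>1$ for large $b$. Hence $G_0=G$ and $w$ is central. In other words, \emph{each local braid fixes the corresponding part of the tuple}.

Choose a node of $C_0$, with data $j,\ell,\gamma,\mu,H$. Let $C$ be the other component through it, and let $n$ be the order of $\tau$ on $C$. Then $\ell$ has denominator $n$. We contradict \eqref{eq:absurd} in each case, using Lemmas \ref{le:weights} and \ref{le:age}.

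\smallbreak
\emph{CASE (1): $j=2$.} The local braid is $\sigma^{2\ell}$. By \eqref{eq:dihedral}, $m$ divides $2\ell$, so $\ell\gamma>1$.

\smallbreak
\emph{CASE (2): $j=3$ and $n=1$.} Since $\gamma>\frac12$, we have $\ell=1$. The local braid is the full twist times $\sigma^c$, where $\sigma$ acts on $(x_1,x_2)$. Here $c/2$ is the length of the node that cuts off this pair, and $c=0$ if there is no such node. Put $g=x_1x_2$ and $m=|g|$. As the braid fixes $(x_1,x_2,x_3)$, the element $x_3$ commutes with $g$, and
\[
x_3\trid x_i=g^{-c-2}x_i,\qquad i=1,2 .
\]
Since $x_3^2=1$, $m$ divides $2(c+2)$, and $g^{c+2}$ is central in $H$. So the $H$-conjugates of $x_3$ lie in $\{x_3,g^{c+2}x_3\}$, and those of $x_1,x_2$ lie in $\D_m$. Therefore $\|\mu\|^2\ge\frac12+\frac4m$, and Lemma \ref{le:weights} (v) gives $\gamma>\frac12+\frac2m$. The contribution to \eqref{eq:absurd} exceeds
\[
\frac12+\frac2m+\frac cm\ge1 .
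\]
Note the case $c=0$: if the full twist fixes a triple, then $\gamma>1$.

\smallbreak
\emph{CASE (3): $j=3$ and $n\ge2$.} If the shape is $(2,1,2)$, then $A(E)\ge\frac12$, so $\ell=\frac12$. The square of the local braid is the full twist. Hence $\gamma>1$ and $A(E)+\ell\gamma>1$.

Otherwise the shape is $(3,1,1)$ and $A(E)\ge\frac13$, so $\ell$ is $\frac13$ or $\frac23$. If $\ell=\frac13$, the local braid shifts the triple cyclically, so $x_1=x_2=x_3$. Then $\gamma>4$ by Lemma \ref{le:weights} (v). If $\ell=\frac23$, write the branch curve locally as $z^3+a_2(t)z+a_3(t)=0$, where $a_3$ has order $2$. The function $a_2/a_3^{2/3}$ is a coordinate on the moduli of $C$. So the age is $\frac23$, and $A(E)+\ell\gamma>1$.

\smallbreak
\emph{CASE (4): $j\ge4$.} Now $\gamma>1$. This excludes $n=1$ and the shapes $(2,1,2)$, $(2,2,1)$, $(4,1,1)$. For the shapes $(3,1,1)$ and $(2,1,1)$, $n$ divides $j$ and the free orbit consists of nodes. If $j\ge6$, then $A(E)+\ell\gamma>1-1/(8|G|)$, and this orbit adds more than $1/(6|G|)$.

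There remains the shape $(2,1,1)$ with $j=4$ and $\ell=\frac12$. Two nodes, of the same length $c/4$, cut off pairs of points. The branch curve has multiplicity $2$, and its discriminant has order $6+c$ in $t$. This order is the Milnor number plus $j-1$, so the singularity is $A_{c+3}$. Its local fundamental group is generated by two meridians, subject to the braid relation of length $c+4$. As the local braid fixes the quadruple, this group maps onto $H$. So $\mu$ is supported on a rack $\D_m$ with $m$ dividing $c+4$. Thus $\|\mu\|^2\ge16/m$ and $\gamma>\frac59+\frac8m$. The three nodes contribute more than
\[
\frac5{18}+\frac4m+\frac cm>1 .
\]
This last contradiction proves the theorem.
\end{proof}

\subsection{Applications}
Theorem B follows from Theorem \ref{th:unmarked} and Lemma \ref{le:gap}.

\begin{example}
Hypothesis (H3) holds for every non-solvable group. So Theorem \ref{th:unmarked} applies to every class of involutions in all but finitely many non-abelian finite simple groups.
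\end{example}

\begin{example}
For the reflections in the Weyl groups $E_6$, $E_7$, $E_8$, the graph $\Gamma(X)$ is strongly regular, with $(k,a)=(20,18)$, $(32,28)$, $(56,48)$. For the transpositions in $\s_d$, $(k,a)=(2d-4,d)$. Theorem \ref{th:unmarked} applies to the first three, and to the last when $d\ge11$.
\end{example}

\begin{remark}\label{rem:dihedral}
Hypothesis (H3) is used only in Lemma \ref{le:weights} (iii). In a dihedral group of twice odd order, four generating reflections with product $1$ have $\gamma^0_\nu=1$. This type requires $\theta<0$, whereas the type $(x,x)$ requires $\theta>0$. So our inequalities do not decide this case.
\end{remark}

\end{document}
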